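\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\renewcommand{\phi}{\varphi}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the attractors of the Ricci flow on standard and exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in all large odd dimensions the normalized Ricci flow has non-round attractors on homotopy spheres. In dimension $4k+1$ they live on the standard sphere, and in dimension $4k+3$ on exotic spheres. They are Sasaki--Einstein metrics on Brieskorn links. Their stability follows from an a priori estimate for K\"ahler--Einstein metrics whose constant grows subexponentially with the dimension.
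\end{abstract}
\maketitle

After normalizing the volume, the fixed points of the Ricci flow
$$\frac{\partial}{\partial t}g_t=-2\Ric(g_t)$$
are the Einstein metrics. The sphere theorems of \cite{Ham,BW,BS} exhibit large open sets of metrics which flow to the round one. Spheres carry many other Einstein metrics. The homogeneous ones were classified in \cite{Zil}, B\"ohm found infinite families in low dimensions \cite{Boh}, and Boyer, Galicki and Koll\'ar found a great number in odd dimensions, also on exotic spheres \cite{BGK}. It is natural to ask whether any of these is seen by an open set of initial conditions. Is the round metric the only attractor on a sphere, and can an exotic sphere have an attractor at all?

Previous work points towards instability. Sbiti \cite{Sbi} determined the flow of all $\mathrm{Sp}(n+1)$-invariant metrics on $S^{4n+3}$. There the round metric is the only attractor, and Jensen's metric is a saddle whose stable manifold bounds its basin. B\"ohm's metrics become arbitrarily unstable along each family \cite{GHP,Ver}, and Sasaki--Einstein manifolds with $b_2>0$ are unstable \cite{SWW}. The stable positive Einstein metrics recorded in the survey \cite{SS} are all homogeneous.

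The goal of this article is to answer both questions in high dimensions.

\begin{main}\label{A}
For every sufficiently large $n$ there is a homotopy sphere $\Sigma^{2n+1}$ with a non-round Einstein metric $g$ of positive scalar curvature which is a local maximum of Perelman's entropy $\nu$. Every solution of the normalized Ricci flow starting near $g$ exists for all time and converges, modulo diffeomorphisms, to an Einstein metric near $g$. If $n$ is even then $\Sigma$ is the standard sphere, and if $n$ is odd then $\Sigma$ is an exotic sphere. In each of these dimensions there are at least $\exp(n^{0.9})$ such pairs $(\Sigma,g)$ with pairwise different entropies.
\end{main}

These metrics are also local maxima of the Yamabe functional, by \cite{Kr2}. We have not computed how large $n$ must be, and we obtain nothing for even-dimensional spheres or for the standard $S^{4k+3}$.

The examples are links of singularities $z_1^{a_1}+\dots+z_N^{a_N}=0$, where $N=n+2$. Let $d$ be the least common multiple of the $a_i$. We call $a=(a_1,\dots,a_N)$ \emph{admissible} if
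\begin{enumerate}
\item[(A1)] $N/2\le a_i\le 5N$ for all $i$,
\item[(A2)] $\sum_i 1/a_i=1+1/d$ and $d\ge\exp(N^{0.9})$,
\item[(A3)] two of the exponents, $p$ and $q$, are odd and coprime to each other and to all remaining exponents.
\end{enumerate}

\begin{main}\label{B}
If $N$ is sufficiently large and $a$ is admissible, then the Sasaki--Einstein metric on the link is a local maximum of $\nu$ and is dynamically stable.
\end{main}

The link fibers over a K\"ahler--Einstein orbifold which, by (A2), is extremely close to being Calabi--Yau. The Einstein condition then forces the base to be very small, so one expects large eigenvalues. For the scalar Laplacian on five-dimensional links this effect was studied in \cite{CJVXY}. Stability, however, concerns tensors, and requires a two-sided pointwise bound on a metric which is not explicit. Yau's second order estimate loses a factor at least exponential in $N$, and this exceeds the factor $d$ that we gain. The heart of the paper is Theorem~\ref{estimate}, which loses only $\exp(N^{8/9+o(1)})$.

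We use several known ideas. Comparing a K\"ahler potential on a Fermat hypersurface with convex functions is due to Y.~Li \cite{Li}, in a fixed dimension. Our zeroth order estimate follows Ko{\l}odziej \cite{Kol}, with auxiliary Monge--Amp\`ere equations as in \cite{GPT}. The passage from the Einstein operator to $\db$-equations on the cone is in the spirit of \cite{Koi,DWW,GHP,EST,HS}, and integrability of Sasaki--Einstein deformations was studied in \cite{vC}.

The paper is organized as follows. Section~1 collects known results. In Section~2 we prove estimates that hold for general K\"ahler potentials, and in Section~3 we apply them to the K\"ahler--Einstein metric. In Section~4 we prove Theorem~\ref{B}. In Section~5 we construct admissible exponents, identify the links, and prove Theorem~\ref{A}.

\section{Preliminaries}

Throughout, $N$ is large and $C,c$ denote positive absolute constants, which may change from line to line. In Sections 1--4, $a$ is admissible.

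\subsection{Stability}
An Einstein metric $g$ is \emph{dynamically stable} if every $C^k$-neighbourhood $\mathcal U$ of $g$, $k\ge3$, contains a $C^{k+5}$-neighbourhood from which the normalized flow exists for all time and converges, modulo diffeomorphisms, to an Einstein metric in $\mathcal U$. Let $\cL=\nabla^*\nabla-2\mathring R$ be the Einstein operator on transverse traceless (TT) tensors, and let $\lambda_1$ be the first positive eigenvalue on functions. The second variation formula for $\nu$ \cite{CHI}, together with \cite[Theorems 1.2 and 1.4]{Kr1} and \cite{Kr2}, gives the following.

\begin{thm}\label{criterion}
Let $(M,g)$ be closed with $\Ric=2n\,g$. Suppose that $\lambda_1>4n$, that $\cL\ge0$, and that every element of $\ker\cL$ is tangent to a curve of Einstein metrics. Then $g$ is a local maximum of $\nu$ and is dynamically stable.
\end{thm}

\subsection{Brieskorn links}
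Set $\beta_i=1/a_i$, $w_i=d/a_i$ and $\eps=1/d$, so that $\sum w_i=d+1$. Let $f=\sum z_i^{a_i}$, $f_i=\partial f/\partial z_i$ and $Y=\{f=0\}\setminus\{0\}$. The group $\CC^*$ acts on $Y$ with weights $w_i$, and $B=Y/\CC^*$ is an orbifold of complex dimension $n$. Sections of $\cO(k)\to B$ are functions on $Y$ of degree $k$. The group $\Gamma=\prod\ZZ/a_i$ acts on $B$, and the functions $u_i=z_i^{a_i}$ identify $B/\Gamma$ with
$$P=\Big\{\sum u_i=0\Big\}\subset\mathbb{CP}^{N-1},\qquad P\cong\mathbb{CP}^n .$$

A \emph{potential} is a smooth $\Gamma$-invariant function $\chi$ on $Y$ such that $\chi(t\cdot z)=\chi(z)+d\log|t|^2$ and $\omega_\chi=i\partial\db\chi$ is a K\"ahler form on $B$. As a function of $u$ it is continuous and plurisubharmonic, and it defines a metric on the hyperplane bundle of $P$. We write $\MA(\chi)$ for $\omega_\chi^n$, scaled to be a probability measure.

By \cite[Theorem 34]{BGK} and \cite[Theorem 4]{BGKT}, if $0<\sum\beta_i-1<\min\beta_i^2$ then $B$ has a K\"ahler--Einstein metric, and the associated Sasaki--Einstein metric on the link has a one-dimensional isometry group. This applies to admissible $a$. By Matsushima's theorem $B$ has no holomorphic vector fields, so the metric is unique \cite{BM,NS} and hence $\Gamma$-invariant. We write it as $\omega=\omega_\phi$, with $\Ric(\omega)=\eps\omega$.

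Let $r^2=\exp(\eps\phi/(n+1))$. Then $\frac i2\partial\db r^2$ is the Ricci-flat K\"ahler cone over the link $(M^{2n+1},g)$, where $M=\{r=1\}$ and $\Ric(g)=2n\,g$. The map $M\to B$ is a Riemannian submersion onto
\begin{equation}\label{scale}
\omega^T=\frac{\eps}{2(n+1)}\,\omega .
\end{equation}
The Reeb field is $n+1$ times the generator of $S^1\subset\CC^*$. We have
\begin{equation}\label{lambda}
\lambda_1(M)>4(n+1).
\end{equation}
Indeed, an eigenfunction of non-zero $S^1$-weight has eigenvalue at least $(n+1)^2$. For invariant functions, (\ref{lambda}) is the Lichnerowicz--Matsushima bound on $B$, which is strict since there are no holomorphic vector fields.

\subsection{Logarithmic coordinates}
Put
$$x_i=\log|u_i|^2,\quad x_*=\max_i x_i,\quad m_j=\max_{i\ne j}x_i,\quad\Theta=\log\sum_i e^{x_i},$$
and let $U_j=\{x_j=x_*\}\subset P$. Since $\sum u_i=0$, we have $m_j\le x_*\le m_j+2\log N$. For a potential $\chi$ let $F_\chi=x_*-\chi$. This is a continuous function on $P$, and we always normalize $\chi$ by $\min F_\chi=0$.

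The residue form $dz_1\wedge\dots\wedge dz_N/df$ has degree $1$. Its square norm times $e^{-\eps\Theta}$ induces a smooth probability measure $\mu$ on $B$, which we also view on $P$. The K\"ahler--Einstein equation reads
\begin{equation}\label{KE}
\MA(\phi)=\text{const}\cdot e^{\eps(\Theta-\phi)}\mu .
\end{equation}

For each $j$, the $u_i$ with $i\neq j$ are homogeneous coordinates on $P$. With respect to Haar measure on the corresponding torus $(\CC^*)^{n+1}/\CC^*$, the density of $\mu$ is $\exp(\sum_i\beta_ix_i-x_j-\eps\Theta)$ times a constant independent of $j$. Let $\mu_j$ be the probability measure with density proportional to $\exp\sum_{i\ne j}\beta_i(x_i-m_j)$. Under $\mu_j$ the arguments of the $u_i$ are uniform and independent of $x$. Given which $x_i$ is largest, the remaining \emph{depths} $m_j-x_i$ are independent exponential variables with means $a_i$.

Comparing densities gives
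$$\mu=c_j\exp\big((1-\beta_j)(m_j-x_j)+o(1)\big)\mu_j,\qquad c_i/c_j\le C.$$
Integrating over $P$ gives $c_j\le CN^2$, and integrating over the $U_j$ gives $c_j\ge c/N$. Hence
\begin{equation}\label{mu}
N^{-C}\mu_j\le\mu\le N^Ce^{(1-\beta_j)(x_*-x_j)}\mu_j .
\end{equation}
In particular $\mu\le N^C\mu_j$ on $U_j$.

\section{General Estimates}

In this section $\chi$ is an arbitrary potential. We first compare it with convex functions. Fix $j$ and regard $\chi$ as a function of $(u_i)_{i\ne j}\in\CC^{n+1}$. For $x\in\mathbb R^{n+1}$, let $S_j(x)$ be the maximum of $\chi$ on the torus $\{|u_i|^2=e^{x_i}\}$. Let $A_j(x)$ be the average of $\chi$ over this torus, convolved in each variable $x_i$ with a fixed bump function supported in $[-1,1]$. Both functions are convex and nondecreasing, and adding a constant to all $x_i$ adds it to their values. Thus $\nabla A_j$ lies in the standard simplex, and $0\le\partial_i^2A_j\le C$.

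\begin{lem}\label{torus}
(a) On every torus, the mean of $e^{c(S_j-\chi)}$ is at most $N^C$. Consequently $S_j-C\log N\le A_j\le S_j+1$.

(b) If $\MA(\chi)\ge\mu/2$, then $\MA(A_j)\ge N^{-C}\mu_j$ and, for $\sigma>0$,
\begin{equation}\label{slope}
\mu_j\{\partial_iA_j>\sigma\}\le N^Ce^{-n\sigma}.
\end{equation}
\end{lem}

\begin{proof}
(a) Rescale the coordinates so that the torus is the unit torus and the maximum $S$ is attained at $(1,\dots,1)$. For $\theta$ in the unit torus, consider the holomorphic disc
$$\gamma_\theta(\zeta)_i=\frac{N\theta_i\zeta+1}{N+\theta_i\zeta},\qquad|\zeta|<N/2 .$$
Its coordinates are bounded by $2N$. Hence $w=S+2\log(2N)-\chi\circ\gamma_\theta$ is nonnegative and superharmonic, with $w(0)\le5\log N$.

In the Riesz decomposition of $w$, let $\varsigma$ be the part of the Riesz measure in $\{|\zeta|<2\}$. Its mass is at most $w(0)/\log(N/4)\le6$. The other terms are nonnegative and harmonic in this disc. By Harnack's inequality, for $|\zeta|=1$,
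$$w(\zeta)\le3w(0)+\int\log\frac N{|\zeta-\zeta'|}\,d\varsigma(\zeta').$$
Jensen's inequality now bounds the mean of $e^{w/12}$ on the unit circle by $N^C$.

For $|\zeta|=1$ and uniform $\theta$, the point $\gamma_\theta(\zeta)$ lies on the unit torus. Its density there is a product of Poisson kernels, and is at least $(\frac{N-1}{N+1})^{N-1}\ge e^{-2}$. This proves the first claim. The second follows by Jensen's inequality.

(b) The function $A_j$ is a smooth average of translates of $\chi$ in logarithmic coordinates. So its complex Hessian is at least the average of the absolutely continuous parts of the translated Hessians. The translations change the density of $\mu_j$ by a bounded factor. Concavity of $\log\det$ and (\ref{mu}) give $\MA(A_j)\ge N^{-C}\mu_j$.

The $\MA(A_j)$-measure of a torus-invariant set is the normalized volume of its image under $\nabla A_j$. The part of the simplex where one coordinate exceeds $\sigma\le1$ has normalized volume $(1-\sigma)^n$. This gives (\ref{slope}).
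\end{proof}

\begin{lem}\label{integrable}
(a) We have $\int e^{cF_\chi/N}d\mu\le N^C$.

(b) If $\MA(\chi)\ge\mu/2$, then $\int e^{cF_\chi/\log N}d\mu\le e^{CN/\log N}$. In particular $\int F_\chi\,d\mu\le CN$.
\end{lem}

\begin{proof}
The normalization gives $0\le S_j(0)\le2\log N$, so $|A_j(0)|\le C\log N$. Let $G=m_j-A_j(x)$. On $U_j$ we have
\begin{equation}\label{split}
F_\chi\le C\log N+G+(S_j-\chi).
\end{equation}
By (\ref{mu}) and Lemma~\ref{torus}(a), it suffices to estimate the exponential moments of $G$ under $\mu_j$. Translate $x$ so that $m_j=0$. Then
$$-A_j(0)\le G\le-A_j(0)+\max_i|x_i|,$$
which proves (a).

For (b), let $\bar x$ be the mean of $x$. By convexity and monotonicity,
$$A_j(0)\le\int A_j(x-\bar x)\,d\mu_j\le\int A_j\,d\mu_j+5N .$$
Thus $\int G\,d\mu_j\le CN$. By Markov's inequality and (\ref{slope}), there is a point $x^0\le0$ with $-A_j(x^0)\le CN$ at which $y=\nabla A_j(x^0)$ satisfies $y_i\le C\log N/N$ for all $i$. The supporting plane at $x^0$ gives $G\le CN+\sum y_i|x_i|$. Let $t=c/\log N$ with $c$ so small that $ta_iy_i\le1/2$. Then
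$$\int e^{t\sum y_i|x_i|}d\mu_j\le\prod_i(1-ta_iy_i)^{-1}\le e^{10tN},$$
because $\sum y_i=1$. This proves (b).
\end{proof}

Let $E\subset P$ be compact with $\mu(E)\le\delta\le1/2$. Choose a smooth $\Gamma$-invariant function $0\le\vartheta\le1$ on $B$, equal to $1$ over $E$, with $\int\vartheta\,d\mu\le2\delta$. Apply Yau's theorem \cite{Yau} on the orbifold $B$ to the probability measure $(\text{const}+\vartheta/4\delta)\mu$. We obtain a potential $\chi_E$ with
\begin{equation}\label{aux}
\tfrac12\mu\le\MA(\chi_E)\le\tfrac1\delta\mu\ \text{ on }P,\qquad\MA(\chi_E)\ge\tfrac1{4\delta}\mu\ \text{ on }E .
\end{equation}

\begin{lem}\label{sup}
Suppose $\MA(\chi)\le e^L\mu$ and $\mu\{F_\chi\ge s\}\le\frac15e^{-L-Kn}$, where $K,L\ge0$. Then
$$\max F_\chi\le s+Ce^{-K}\big(L+(K+1)N\big)\log N .$$
In particular, if $\mu/2\le\MA(\chi)\le e^L\mu$ then $\max F_\chi\le C(N+L)\log N$.
\end{lem}

\begin{proof}
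Let $E=\{F_\chi\ge s\}$, $\delta=\frac15e^{-L-Kn}$ and $\kappa=e^{-K}$. Consider a maximum point of
$$F_\chi-\kappa F_{\chi_E}=(1-\kappa)x_*+\kappa\chi_E-\chi .$$
If it lies in $U_j$, it remains a local maximum when $x_*$ is replaced by the pluriharmonic function $x_j$. Hence $\kappa^n\MA(\chi_E)\le\MA(\chi)$ there. By (\ref{aux}) the point is not in $E$. Therefore $F_\chi\le s+\kappa F_{\chi_E}$ everywhere.

Lemma~\ref{integrable}(b), applied to $\chi_E$, shows that the hypothesis holds again with $K+1$ in place of $K$, once $s$ is increased by $Ce^{-K}(L+(K+1)N)\log N$. Iterating and summing proves the first claim. The second follows by taking $K=0$ and using Lemma~\ref{integrable}(b) for $\chi$.
\end{proof}

\section{The K\"ahler--Einstein Metric}

We now take $\chi=\phi$. Write $F=F_\phi$ and $\xi_i=x_i-\phi$, so that $F=\max\xi_i$. Let $\Delta=\operatorname{tr}_\omega i\partial\db$, and let $B^\circ\subset B$ be the set where all $z_i\neq0$. On $B^\circ$ we have $\Delta\xi_i=-n$.

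For $i\ne j$, consider the holomorphic vector fields
$$W_{ij}=u_j\Big(\frac\partial{\partial u_j}-\frac\partial{\partial u_i}\Big),\qquad V_{ij}=z_i^{a_i-1}W_{ij}=\beta_jz_i^{a_i-1}z_j\frac\partial{\partial z_j}-\beta_iu_j\frac\partial{\partial z_i}.$$
The first is defined on $B^\circ$ and the second on all of $Y$. Measuring the $\omega$-length of their projections to $B$, set
$$\ell_{ij}=\log|W_{ij}|^2-(1-\beta_i)(x_*-x_i)=\log|V_{ij}|^2-(1-\beta_i)x_* .$$
By the second expression, $\ell_{ij}$ is bounded above on $B$.

\begin{thm}\label{estimate}
For all $i\ne j$,
\begin{align}
|\partial\xi_i|^2&\le N^2(\log N)^Ce^{\beta_i(x_*-x_i)},\label{gradient}\\
\ell_{ij}&\le N^{8/9}(\log N)^C.\label{upper}
\end{align}
\end{thm}

The first inequality bounds $\omega$ from below and the second from above. We begin with the potential itself.

\begin{lem}\label{C0}
We have $\mu/2\le\MA(\phi)\le2\mu$ and $0\le F\le CN\log\log N$.
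\end{lem}

\begin{proof}
Note that $F\le\Theta-\phi\le F+\log N$. By Lemma~\ref{integrable}(a) and Jensen's inequality, the constant in (\ref{KE}) lies in $[\frac12,1]$. So Lemma~\ref{sup} applies with $L=\eps(\max F+\log N)$. Since $\eps\le\exp(-N^{0.9})$, it gives $\max F\le CN\log N$ and $L=o(1)$. This proves the first claim.

To improve the bound on $F$, we use the Monge--Amp\`ere energy $\mathbf E$ of continuous plurisubharmonic metrics on the hyperplane bundle of $P$. It is defined up to a constant by $d\mathbf E=\MA$, and it satisfies $\mathbf E(\chi)-\mathbf E(\phi)\le\int(\chi-\phi)\MA(\phi)$ (see e.g.\ \cite{BB}).

Fix $j$. For $\sigma\in\mathbb R^{n+1}$, let $T_\sigma$ multiply each $u_i$, $i\neq j$, by $e^{\sigma_i/2}$. The difference $\mathbf E(\chi\circ T_\sigma)-\mathbf E(\chi)$ does not depend on $\chi$, so it is linear in $\sigma$. It is symmetric, as one sees by taking the Fubini--Study metric, and it equals $1$ for $\sigma=(1,\dots,1)$. Hence it is the mean of the $\sigma_i$. Since $\phi\circ T_\sigma\le S_j(\sigma)+x_*$, Lemma~\ref{integrable}(b) gives
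$$\frac1{n+1}\sum_{i\neq j}\sigma_i\le S_j(\sigma)+\int F\,\MA(\phi)\le S_j(\sigma)+CN .$$
So in (\ref{split}) we have $G\le CN+\frac1{n+1}\sum_{i\ne j}(m_j-x_i)$. It follows that $\int e^{cF}d\mu\le e^{CN}$. Now apply Lemma~\ref{sup} with $K=2\log\log N$ and $s=CKN$.
\end{proof}

\begin{proof}[Proof of (\ref{gradient})]
Give $\cO(w_i)$ the metric $e^{-\beta_i\phi}$, which has curvature $\beta_i\omega$. By Lemma~\ref{C0}, the section $z_i$ satisfies $|z_i|^2=e^{\beta_i\xi_i}\le(\log N)^C$. Since $\Ric(\omega)>0$, the Bochner formulas (see e.g.\ \cite{Tia}) give
$$\Delta|z_i|^2=|\nabla z_i|^2-n\beta_i|z_i|^2,\qquad\Delta|\nabla z_i|^2\ge-(n+2)\beta_i|\nabla z_i|^2 .$$
The maximum principle for $|\nabla z_i|^2+2(n+2)\beta_i|z_i|^2$ yields
\begin{equation}\label{dz}
|\nabla z_i|^2\le4(n+1)\beta_i\max|z_i|^2\le(\log N)^C .
\end{equation}
Finally, $|\nabla z_i|^2=\beta_i^2|\partial\xi_i|^2e^{\beta_i\xi_i}$ and $-\xi_i\le x_*-x_i$.
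\end{proof}

The barrier for the second order estimate is the continuous function $\psi_i=A_i-\phi$ on $P$, where $A_i$ is formed from $\phi$. It is smooth on $B^\circ$. We will use the following form of the maximum principle. If $Q$ is smooth and bounded above on $B^\circ$, then there are points along which $Q\to\sup Q$ and $\limsup\Delta Q\le0$. To find them, maximize $Q+t\sum\xi_l$ and let $t\to0$.

\begin{lem}\label{barrier}
On $B^\circ$ we have $\Delta\psi_i\ge\max(\ell_{ij},0)-C\log N$ for all $j\ne i$.
\end{lem}

\begin{proof}
Let $0<t_1\le\dots\le t_n$ be the eigenvalues of $i\partial\db A_i$ with respect to $\omega$, so that $\Delta\psi_i=\sum(t_l-1)$. By Lemma~\ref{torus}(b), Lemma~\ref{C0} and (\ref{mu}),
\begin{equation}\label{det}
\sum_l\log t_l\ge-(1-\beta_i)(x_*-x_i)-C\log N .
\end{equation}
In the coordinates $(u_l)_{l\ne i}$, the field $W_{ij}$ generates the scaling of $u_j$. Hence $t_1|W_{ij}|^2\le\partial_j^2A_i\le C$. Using $t-1\ge\log t$, we get
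$$\Delta\psi_i\ge-1+\sum_{l\ge2}\log t_l\ge\ell_{ij}-C\log N .$$

It remains to show $\Delta\psi_i\ge-C\log N$. If $|u_i|\ge\frac12\max_l|u_l|$, this follows directly from (\ref{det}). Otherwise choose $j$ with $x_j=x_*$. Then
$$|W_{ij}(\xi_j-\xi_i)|=|1+u_j/u_i|\ge\tfrac12|u_j/u_i| .$$
With (\ref{gradient}) this gives $\ell_{ij}\ge-C\log N$, and we apply the inequality already proved.
\end{proof}

\begin{lem}\label{small}
We have $-C\log N\le\psi_i\le CN^{2/3}(\log N)^2$.
\end{lem}

\begin{proof}
The lower bound is Lemma~\ref{torus}(a). Let $L=N^{1/3}$. We first claim that, for suitable $C$,
\begin{equation}\label{rare}
E=\{\psi_i\ge CL^2\}\quad\text{satisfies}\quad\mu(E)\le e^{-L}.
\end{equation}
On $U_i$ this follows from Lemma~\ref{torus}(a) and (\ref{mu}).

Now consider $U_j$ with $j\neq i$. Let $x=(x_l)_{l\ne j}$, and let $x^\uparrow$ be obtained by raising $x_i$ to $m_j$. On the torus which defines $S_i$, the $|u_l|$ with $l\neq i$ are unchanged, and $\log|u_i|^2\le m_j+4\log N$. Hence $S_i\le S_j(x^\uparrow)+4\log N$. By convexity,
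$$\psi_i\le C\log N+(S_j-\phi)+\partial_iA_j(x^\uparrow)\,(m_j-x_i).$$
Outside a set of $\mu_j$-measure $N^Ce^{-2L}$, we have $S_j-\phi\le CL$ and $m_j-x_i\le10NL$.

The last term vanishes unless $t=x_i-\max_{l\ne i,j}x_l$ is negative. Under $\mu_j$, the variable $t$ is independent of the differences of the other coordinates, and it lies in $[0,1]$ with probability at least $c/N$. Since $\partial_iA_j$ is nondecreasing in $x_i$, (\ref{slope}) gives
$$\mu_j\{t<0,\ \partial_iA_j(x^\uparrow)>2L/n\}\le CN\,\mu_j\{\partial_iA_j>2L/n\}\le N^Ce^{-2L}.$$
Summing over $j$ proves (\ref{rare}).

Take $\chi_E$ as in (\ref{aux}) with $\delta=e^{-L}$. By the arithmetic-geometric mean inequality, $\Delta(\chi_E-\phi)\ge L-\log8$ on $E$. By Lemma~\ref{barrier}, for $\kappa=C\log N/L$ the function
$$Q=(1-\kappa)\psi_i+\kappa(\chi_E-\phi)=(1-\kappa)\psi_i+\kappa(F-F_{\chi_E})$$
satisfies $\Delta Q\ge1$ on $E\cap B^\circ$. So its supremum is approached outside $E$. Both $F$ and $F_{\chi_E}$ lie in $[0,CN\log N]$ by Lemma~\ref{sup}. Therefore $\psi_i\le CL^2+C\kappa N\log N$, as claimed.
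\end{proof}

\begin{proof}[Proof of (\ref{upper})]
Let $R=N^{8/9}$ and $K=N^{2/9}$. We smooth $F$ at scale $R$ by setting $F_R=R\log\sum e^{\xi_l/R}$, so that $F\le F_R\le F+R\log N$. The weights $p_l=e^{(\xi_l-F_R)/R}$ sum to $1$ and satisfy $p_l\le e^{-(x_*-x_l)/R}$. Separating the indices with $x_*-x_l\le N$ from the others, we see that $\sum p_le^{\beta_l(x_*-x_l)}\le C$. By (\ref{gradient}),
$$\Delta F_R\le\frac1R\sum p_l|\partial\xi_l|^2\le\frac{N^2(\log N)^C}R .$$
Consider
$$Q=\ell_{ij}+(1-\beta_i)(F-F_R)+K\psi_i=\log|W_{ij}|^2+(1-\beta_i)(\xi_i-F_R)+K\psi_i .$$
It is bounded above and smooth on $B^\circ$. Since $W_{ij}$ is holomorphic, $\Delta\log|W_{ij}|^2\ge-\eps$. Lemma~\ref{barrier} gives
$$\Delta Q\ge-N-\frac{N^2(\log N)^C}R+K(\ell_{ij}-C\log N).$$
The maximum principle and Lemma~\ref{small} now show that, everywhere,
$$\ell_{ij}\le\Big(\frac{N^2}{RK}+R+KN^{2/3}\Big)(\log N)^C .$$
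Each of the three terms in parentheses equals $N^{8/9}$.
\end{proof}

\section{Stability of the Links}

We first turn Theorem~\ref{estimate} into a spectral gap on $B$. In this section $\Lambda$ stands for $\exp(N^{8/9}(\log N)^C)$, and $\lesssim$ means an inequality up to a factor $N^C$. A $(0,1)$-form $s$ with values in $T_B\otimes\cO(k)$ is \emph{symmetric} if $\omega(s(\cdot),\cdot)$ is a symmetric tensor.

\begin{prop}\label{gap}
Let $s$ be either a primitive $(1,1)$-form with values in $\cO(k)$, $k\in\{0,-1\}$, or a symmetric $(0,1)$-form with values in $T_B\otimes\cO(k)$, $k=-1$. Then, for the $L^2$ norms defined by $\omega$ and $e^{-k\eps\phi}$,
$$\|s\|\le\Lambda\big(\|\db s\|+\|\db^*s\|\big).$$
\end{prop}

\begin{proof}
Let $\rho=(1-N^{-2})\Theta+N^{-2}\phi$. Then $|\rho-x_*|\le\log N$ and $i\partial\db\rho\ge N^{-2}\omega$. In the intermediate steps we give each $\cO(k)$ the metric $e^{-k\eps\rho}$. For $|k|\le1$ this is within a factor $2$ of the metric in the statement.

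Suppose $|k|\ge d/6N$. Since $n\ge3$ and $\Ric(\omega)>0$, the Kodaira--Nakano inequalities \cite[Chapter VII]{Dem} bound the $\db$-Laplacian below by $N^{-C}$ on $(0,1)$-forms and $(0,2)$-forms with values in $\cO(k)$. By Hodge theory, each such form $v$ can be written as
\begin{equation}\label{hodge}
v=\db t+v',\qquad\|t\|\lesssim\|v\|,\quad\|v'\|\lesssim\|\db v\| .
\end{equation}

Moreover, $\cO(d-1)$ has no holomorphic sections. To see this, note that modulo $p$ all weights vanish except that of the variable with exponent $p$, which is $1$ since $\sum w_i=d+1$. So a monomial of degree $d-1$ contains this variable to a power at least $p-1$. The same holds for $q$, and the degree would be at least $d(2-1/p-1/q)>d$. The spectral bound on $(0,1)$-forms therefore gives
\begin{equation}\label{nosections}
\|t\|\lesssim\|\db t\|\quad\text{for all sections $t$ of }\cO(d-1).
\end{equation}

\emph{The tangent bundle.} Let $\cV=\bigoplus\cO(w_i)$, and let $\cT$ be the kernel of $df:\cV\to\cO(d)$. The projection $\pi:\cT\to T_B$ has kernel spanned by $Z=\sum\beta_iz_i\partial/\partial z_i$. Let $\iota:T_B\to\cT$ be the horizontal lift, with image $\ker\partial\phi$. Let $\tau=df^*/|df|^2$ be the orthogonal right inverse of $df$. We claim that, pointwise,
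\begin{equation}\label{maps}
|\pi|\le\Lambda,\qquad|\iota|+|df|+|\tau|+|\db\tau|\lesssim1 .
\end{equation}

On $U_j$, an element of $\cT$ with components $v^i$ equals $-\sum_{i\ne j}a_iv^iV_{ij}/u_j$. Since $|V_{ij}/u_j|^2=e^{\ell_{ij}-\beta_ix_*}$, the bound on $\pi$ follows from (\ref{upper}). The components of $\iota$ are the $\nabla z_i$, which are bounded by (\ref{dz}).

Next, $|f_i|^2=a_i^2e^{(1-\beta_i)(x_i-\rho)}$, so $|df|$ and $|\tau|$ are $\lesssim1$. Also $|\db\tau|\le2|\nabla df|/|df|^2$, and
$$\nabla f_i=(1-\beta_i)f_i\,\partial\Big(\xi_i-(1-N^{-2})\log\sum_le^{\xi_l}\Big).$$
By (\ref{gradient}), both $|f_i||\partial\xi_i|$ and $e^{\xi_l-F}|\partial\xi_l|$ are $\lesssim1$. This proves (\ref{maps}).

\emph{The first case.} We use the exact sequence $0\to\cO(k-d)\to\cV^*(k)\to\cT^*(k)\to0$. For a form $v$ with values in $\cT^*(k)$, let $\tilde v$ be its orthogonal lift. Then
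$$\db\tilde v=\widetilde{\db v}+df\cdot b(v),\qquad|b(v)|\lesssim|v|,\qquad\db b(v)=-b(\db v),$$
where the last identity follows from $\db^2=0$. Take $v=\pi^*s$, viewed as a $(0,1)$-form. By (\ref{hodge}) we can write $b(v)=\db t_1+v_1$, with $\|t_1\|\lesssim\|v\|$ and $\|v_1\|\lesssim\|\db v\|$. Then $\|\db(\tilde v-df\cdot t_1)\|\lesssim\|\db v\|$. Applying (\ref{hodge}) to $\tilde v-df\cdot t_1$ and projecting to $\cT^*(k)$, we find
$$v=\db t+v',\qquad\|t\|\le\Lambda\|s\|,\quad\|v'\|\le\Lambda\|\db s\| .$$
Write $t=\pi^*\iota^*t+t(Z)\,\partial\phi$ and restrict to horizontal vectors. This gives
$$s=\db(\iota^*t)+\iota^*v'+(\text{a multiple of }\omega).$$
Pairing with the primitive form $s$ yields $\|s\|^2\le\Lambda\|s\|(\|\db^*s\|+\|\db s\|)$.

\emph{The second case.} Let $v=\iota s$. The vertical part of $\db v$ is the antisymmetrization of $\omega(s(\cdot),\cdot)$, which vanishes. So $\db v=\iota\db s$. Apply (\ref{hodge}) in $\cV(-1)$ to write $v=\db t+v'$. The section $t_0=df(t)$ of $\cO(d-1)$ satisfies $\db t_0=-df(v')$. By (\ref{nosections}), $\|t_0\|+\|\db t_0\|\lesssim\|\db s\|$. Both $t-\tau t_0$ and $v'+\db(\tau t_0)$ take values in $\cT(-1)$, so
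$$s=\db\,\pi(t-\tau t_0)+\pi\big(v'+\db(\tau t_0)\big).$$
Pairing with $s$ and using (\ref{maps}) gives
$$\|s\|^2\le\Lambda\big((\|s\|+\|\db s\|)\|\db^*s\|+\|s\|\|\db s\|\big),$$
which implies the claim.
\end{proof}

We now pass to the Ricci-flat cone $Y$. Let $X=r\partial_r$. We say that a tensor $T$ has \emph{order} $\alpha$ if $\nabla_XT=\alpha T$, and that it is \emph{harmonic} if the Lichnerowicz Laplacian $\Delta_L$ annihilates it. This operator commutes with the divergence and with parallel bundle maps. Hermitian symmetric tensors correspond to $(1,1)$-forms, and anti-Hermitian ones to symmetric $T^{1,0}$-valued $(0,1)$-forms. In both cases $\Delta_L=2(\db\db^*+\db^*\db)$, see \cite[Chapter 12]{Bes}.

If $T$ is harmonic of order $\alpha$, then $\hat T=r^{-n-\alpha}T$ has order $-n$ and satisfies
\begin{equation}\label{hat}
\Delta_L\hat T=(n+\alpha)^2r^{-2}\hat T .
\end{equation}
For tensors of order $-n$ we can integrate by parts over an annulus, since the two boundary terms cancel. For a $1$-form this gives $(n+\alpha)^2\int_M|T|^2=\int_M|\nabla\hat T|^2\ge n^2\int_M|T|^2$. So there are no non-zero harmonic $1$-forms of order in $(-2n,0)$.

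\begin{lem}\label{horizontal}
Let $s\neq0$ be a primitive $(1,1)$-form, or a symmetric $T^{1,0}$-valued $(0,1)$-form, on $Y$. Suppose $s$ is horizontal over $B$, harmonic of order $\alpha\in[-n,0]$, and of $S^1$-weight $k$. Then $s$ is of the second kind, $\alpha=k=0$, and $s$ is the lift of a $\db$-harmonic form on $B$.
\end{lem}

\begin{proof}
Up to a power of $r$, $s$ is the lift $s_0$ of an $\cO(k)$-valued form on $B$, which we also call $s$. The lift has order $\alpha_0=k(n+1)-2$ in the first case and $\alpha_0=k(n+1)$ in the second. On $M$ we have the orthogonal decomposition
$$\db\hat s=\db s_0-(n+\alpha_0)\,\db\log r\wedge s_0,\qquad|\db\log r|^2=\tfrac12 .$$
The form $\db s_0$ projects to $\db s$ on $B$. Testing against horizontal sections shows that the horizontal part of $\db^*\hat s$ is the lift of $\db^*s$. Integrating (\ref{hat}) therefore gives, with respect to $\omega^T$,
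$$\|\db s\|^2+\|\db^*s\|^2+\tfrac12(n+\alpha_0)^2\|s\|^2\le\tfrac12(n+\alpha)^2\|s\|^2\le\tfrac12n^2\|s\|^2 .$$
Thus $|n+\alpha_0|\le n$, and $k\in\{0,-1\}$. By (\ref{scale}), with respect to $\omega$ we have $\|\db s\|^2+\|\db^*s\|^2\le Cn\eps\|s\|^2$. Since $0.9>8/9$, we have $n\eps\Lambda^2\to0$. So Proposition~\ref{gap} excludes every case except the second with $k=0$. In that case $\alpha_0=0$, and the displayed inequality forces $\alpha=0$ and $\db s=\db^*s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We verify the hypotheses of Theorem~\ref{criterion}. The first is (\ref{lambda}).

\emph{Linear stability.} Let $h\neq0$ be a TT tensor on $M$ with $\cL h=\lambda h$ and $\lambda\le0$. On the cone one has (see \cite{GHP,HS})
$$\Delta_L(r^{2+\alpha}h)=r^\alpha\big(\lambda-\alpha(\alpha+2n)\big)h .$$
Taking $\alpha=-n$ and integrating by parts, we get $\lambda+n^2\ge0$. Hence $\lambda=\alpha(\alpha+2n)$ for some $\alpha\in[-n,0]$. Then $H=r^{2+\alpha}h$ is harmonic and trace-free of order $\alpha$, with $H(X,\cdot)=0$.

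The Hermitian part $H'$ of $H$ is harmonic and trace-free. Its divergence is a harmonic $1$-form of order $\alpha-1\in(-2n,0)$, so it vanishes. Since $\nabla X=\mathrm{Id}$ and the curvature annihilates $X$, the $1$-form $\theta=H'(X,\cdot)$ is harmonic and coclosed, and the function $\theta(X)$ is harmonic of order $\alpha+2$.

The flux of $\theta$ through $\{r=t\}$ is independent of $t$ and scales with a positive power of $t$. So $\theta(X)$ has mean zero on $M$. Its eigenvalue there is $(\alpha+2)(\alpha+2+2n)\le4(n+1)$, and hence $\theta(X)=0$ by (\ref{lambda}).

Thus $\theta$ restricts to a coclosed $1$-form on $M$ with Hodge eigenvalue $(\alpha+2)(\alpha+2n)\le4n$. Since $\Ric(g)=2n\,g$, it is dual to a Killing field, which must be a multiple of the Reeb field $JX$. But $\theta(JX)=H'(X,JX)=0$. So $\theta=0$, and $H'$ is horizontal. Applying Lemma~\ref{horizontal} to its $S^1$-weight components gives $H'=0$.

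Now $H$ is anti-Hermitian with $H(X,\cdot)=0$, so it is horizontal too. Lemma~\ref{horizontal} shows that $\lambda=0$, and that $h$ is the lift of the tensor defined by a symmetric harmonic $(0,1)$-form $s$ with values in $T_B$. In particular $\cL\ge0$.

\emph{Integrability.} We have $H^1(B,\cV)=0$ and $H^2(B,\cO)=0$ by Kodaira vanishing. So the maps
$$H^0(B,\cO(d))\to H^1(B,\cT)\to H^1(B,T_B)$$
are onto. Their composition is the Kodaira--Spencer map of the family $\{f+m=0\}$, where $m$ is a small polynomial of degree $d$. The linearized K\"ahler--Einstein operator $\Delta+\eps$ is invertible by (\ref{lambda}) and (\ref{scale}). The implicit function theorem therefore gives a smooth family $g_m$ of Sasaki--Einstein metrics on $M$ with the same Reeb field (compare \cite{vC}).

The derivative $\dot g$ in a direction $m$ solves the linearized Einstein equation. So it is the sum of a Lie derivative and an element of $\ker\cL$ \cite[12.30]{Bes}. We must show that these elements fill $\ker\cL$.

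Suppose $h\in\ker\cL$ is orthogonal to all of them, and hence to all $\dot g$. Let $s$ be as above. The horizontal anti-Hermitian part of $\dot g$ is the symmetrization of $g(\dot J\,\cdot,J\,\cdot)$, where $\dot J$ is the variation of the complex structure of $B$. Hence $\langle h,\dot g\rangle$ is, up to a fixed non-zero factor, the real part of the pairing of $s$ with a Kodaira--Spencer representative. Since $s$ is harmonic and every class occurs, $s=0$.

After composing with diffeomorphisms, every element of $\ker\cL$ is thus tangent to a curve of Einstein metrics.
\end{proof}

\section{Standard and Exotic Spheres}

It remains to find admissible exponents. By the prime number theorem we can choose distinct primes $n_1,\dots,n_{12}$, each equal to $(1+o(1))(N/3)^{1/12}$. Set
$$\Pi=n_1\cdots n_{12},\qquad b=6\Pi=(2+o(1))N,\qquad p=2b-1,\qquad q=2b+1 .$$
Let $\cP_0$ be the set of primes in $[N^{11/12},2N^{11/12}]$ which do not divide $pq$. Then $N^{0.91}\le|\cP_0|\le CN^{11/12}/\log N$.

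\begin{lem}\label{subsets}
At least $\exp(N^{0.9})$ subsets $\cP\subset\cP_0$ satisfy $|\cP|\ge N^{0.9}$ and $\prod_{\ell\in\cP}\ell\equiv1\pmod{pq}$.
\end{lem}

\begin{proof}
Let $G=(\ZZ/pq)^*$, so that $|G|\le17N^2$. Choose a minimal subgroup $H$ among those containing at least the proportion $1-\log[G:H]/(2\log|G|)$ of $\cP_0$. Let $S=\cP_0\cap H$. Then $|S|\ge|\cP_0|/2$, and every proper subgroup of $H$ misses at least $c|\cP_0|/\log N$ elements of $S$.

Let $\chi$ be a nontrivial character of $H$. We claim that $|1-\chi(\ell)|\ge N^{-0.3}$ for at least $c|\cP_0|/\log N$ primes $\ell\in S$. If $\chi$ has order at most $N^{0.3}$, this holds for all $\ell$ outside its kernel. Otherwise, at most $CN^{1.7}$ elements of $H$ satisfy $|1-\chi|\le2N^{-0.3}$. Products of two primes in $S$ are smaller than $pq$, so different pairs give different residues. Hence at most $CN^{0.85}$ primes in $S$ have $|1-\chi(\ell)|<N^{-0.3}$, which proves the claim.

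It follows that $\prod_{\ell\in S}|1+\chi(\ell)|/2\le\exp(-N^{0.3})$. By orthogonality of characters, at least $2^{|S|}/(2|H|)$ subsets of $S$ have product $1$. At most $\exp(N^{0.9}\log N)$ of them have fewer than $N^{0.9}$ elements.
\end{proof}

\begin{prop}\label{exponents}
For each such $\cP$, let $D=\prod_{\ell\in\cP}\ell$. There is an admissible $a$ with $d=bDpq$, consisting of
\begin{itemize}
\item $p$ and $q$, once each,
\item the numbers $2\ell n_j$ with $\ell\in\cP$, each a multiple of $8$ times, and $o(N)$ times in total,
\item $b$ and $b/3$, with positive multiplicities $y_1$ and $y_2$,
\item one copy of $b/2$ if $N$ is even.
\end{itemize}
\end{prop}

\begin{proof}
Since $1/p+1/q=1/b+1/(bpq)$, the reciprocals of the exponents other than $p,q$ must sum to
$$R=1-\frac1b-\frac{D-1}{bDpq}.$$
By the choice of $\cP$, the number $bDR$ is an odd integer. For each $\ell\in\cP$, choose an integer $v_\ell\in[12\Pi,13\Pi]$ with $24v_\ell D/\ell\equiv bDR\pmod\ell$.

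Write $v_\ell=\sum_jc_{\ell j}\Pi/n_j$ with integers $0\le c_{\ell j}\le13n_j$. To do so, choose $c_{\ell j}<n_j$ for $j\le11$ by the congruence modulo $n_j$, and solve for the last coefficient, which is then positive. Take $8c_{\ell j}$ copies of $2\ell n_j$. These exponents lie in $[N,4N]$, and there are $O(N/\log N)$ of them in total. For fixed $\ell$ their reciprocals sum to $24v_\ell/(b\ell)$.

What remains of $R$ is $t/b$, where $t=(2+o(1))N$ is an odd integer. Let $\delta=1$ if $N$ is even and $\delta=0$ otherwise. We need
$$y_1+3y_2=t-2\delta,\qquad y_1+y_2=N-2-\delta-8\sum c_{\ell j}.$$
Both right-hand sides are odd, so there is an integer solution, and $y_1,y_2=(\frac12+o(1))N$. The least common multiple of the exponents is $bDpq\ge\exp(N^{0.9})$. Conditions (A1)--(A3) follow.
\end{proof}

We recall Brieskorn's description of the links \cite{Bri} (see also \cite[\S\S8--9]{Mil}). Condition (A3) implies that $M$ is a homotopy sphere. If $N$ is even, $M$ is standard provided the characteristic polynomial of the monodromy takes a value $\equiv\pm1\pmod8$ at $-1$. If $N$ is odd, $M$ is $\pm\sigma/8$ times the generator of the cyclic group $bP_{2N-2}$, which has even order \cite{KM}. Here
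$$\sigma=\sum_{0<j_i<a_i}\operatorname{sign}\sin\Big(\pi\sum_i\frac{j_i}{a_i}\Big)$$
is the signature of the Milnor fiber.

\begin{prop}\label{type}
The links of Proposition~\ref{exponents} are standard spheres for even $N$ and exotic spheres for odd $N$.
\end{prop}

\begin{proof}
Let $N$ be even. Up to sign, the value at $-1$ of the characteristic polynomial of $a$ is the value at $1$ of that of $(a,2)$. The latter is $\pm1$, since by (A3) the link of $(a,2)$ is also a homotopy sphere.

Let $N$ be odd. We show that $\sigma\equiv8\pmod{16}$. We work in the group ring of $\mathbb Q$ modulo the relation $[1]=-[0]$, and put $\kappa_m=\sum_{0<j<m}[j/m]$. Then $\sigma$ is the value on $\prod_{a_i\ne p,q}\kappa_{a_i}$ of the linear functional
$$s([t])=\sum_{0<i<p,\ 0<i'<q}\operatorname{sign}\sin\pi\Big(t+\frac ip+\frac{i'}q\Big).$$
The $t$ which occur have denominators prime to $pq$. So no term vanishes, and $s([t])$ is even.

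For even $m$ we have $\kappa_m^2\equiv\sum_j[2j/m]=-[0]\pmod2$, because the terms $j$ and $j+m/2$ cancel. Hence $\kappa_m^8\equiv[0]\pmod8$. Modulo $16$ we may therefore discard all the exponents $2\ell n_j$, and
$$\sigma\equiv s\big(\kappa_b^{y_1}\kappa_{b/3}^{y_2}\big)\pmod{16}.$$

For $0<j<b$, the inequality $i/p+i'/q<j/b$ is equivalent to
$$2b(i+i'-2j)+(i-i')<-j/b .$$
It holds exactly when $i+i'<2j$, or when $i+i'=2j$ and $i<i'$. So it has $2j(j-1)$ solutions. Using the symmetry $(i,i')\mapsto(p-i,q-i')$, we find
$$s([j/b])=4j(j-1)+4(b-j)(b-j-1)-(p-1)(q-1)=-8j(b-j).$$
This also holds for $j=0$. As $b$ is even, $s([j/b])/8\equiv j\pmod2$ for all integers $j$.

Since $y_1+y_2$ is odd, $\kappa_b^{y_1}\kappa_{b/3}^{y_2}$ is congruent modulo $2$ to $\kappa_m$, with $m=b$ or $m=b/3$. In both cases $m\equiv2\pmod4$ and $b/m$ is odd. Hence $\sigma/8\equiv m(m-1)/2\equiv1\pmod2$.
\end{proof}

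\begin{proof}[Proof of Theorem~\ref{A}]
Take $N=n+2$ and apply Theorem~\ref{B} to the exponents of Proposition~\ref{exponents}. The metrics are not round, since their isometry groups are one-dimensional. The diffeomorphism type is given by Proposition~\ref{type}.

For Einstein metrics with $\Ric=2n\,g$, the entropy is $\log\operatorname{Vol}$ plus a dimensional constant. By the volume formula for hypersurface links (see \cite{GMSY}),
$$\frac{\operatorname{Vol}(M,g)}{\operatorname{Vol}(S^{2n+1})}=\frac1{(n+1)^{n+1}}\cdot\frac{\prod a_i}{d^{\,n+1}} .$$
A prime $\ell\in\cP_0$ divides the reduced denominator of the last fraction exactly when $\ell\in\cP$. So the sets $\cP$ of Lemma~\ref{subsets} give pairwise different entropies.
\end{proof}

\end{document}
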